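\documentclass[a4paper,12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\p}{\partial}
\newcommand{\D}{\mathbf D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\ps}[2]{\langle#1,#2\rangle}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\elim}{ess\,lim\,sup}

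\begin{document}
\title[Unique continuation for symmetric hyperbolic systems]
{Unique continuation for symmetric hyperbolic systems through intersonic hypersurfaces and corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Cauchy uniqueness for first-order symmetric systems with Lipschitz coefficients across pseudo-convex hypersurfaces whose normal matrix has Lorentzian signature. The characteristics which cross the hypersurface may have arbitrary, variable multiplicities. In particular, elastic and electromagnetic waves in a time-independent, fully anisotropic medium have unique continuation across every hypersurface whose speed lies strictly between the two largest wave speeds. We also answer the uniqueness question for the ill-posed characteristic problem on a simple fastest front: uniqueness holds when the ray is not conically refracted, and it can fail otherwise.
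\end{abstract}
\maketitle
\noindent 35B60--35A02--35L40--74J05
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\subsection{Background}
The equations of elasticity, crystal optics and magnetohydrodynamics are symmetric hyperbolic systems. Their initial value problem is classical, but little is known about continuation through time-like hypersurfaces. We start by describing the available methods and the point at which they stop.

Let $\cU\subset\R^n$ be open and let $A_1,\dots,A_n$ be locally Lipschitz functions on $\cU$ with values in the Hermitian $m\times m$ matrices. We set
\begin{equation}\label{symbol}
L(x,\xi)=\sum_{1\le j\le n}A_j(x)\xi_j,\qquad p(x,\xi)=\det L(x,\xi),\qquad L=L(x,D),
\end{equation}
with $D=-i\p$, and we consider functions $u\in L^2_{loc}(\cU;\C^m)$ such that
\begin{equation}\label{ineq}
Lu\in L^2_{loc}(\cU;\C^m),\qquad |Lu|\le C|u|\quad\text{almost everywhere.}
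\end{equation}
Let $\psi$ be a real $C^2$ function with $\psi(x_0)=0$ and $N=d\psi(x_0)\ne0$. The question is whether
\begin{equation}\label{uc}
u=0\ \text{ in }\{\psi<0\}\quad\Longrightarrow\quad u=0\ \text{ near }x_0.
\end{equation}

\subsubsection*{Space-like hypersurfaces}
If the normal matrix $L(x_0,N)$ is definite, \eqref{uc} follows from the energy method of K.~O.~Friedrichs \cite{F54}, whatever the multiplicities of the characteristics. The Carleman estimate of \cite{FTY} is a weighted inequality of this kind.

\subsubsection*{Analytic coefficients}
For a linear system with analytic coefficients, Holmgren's theorem gives \eqref{uc} as soon as $L(x_0,N)$ is invertible \cite[Section 8.6]{H1}. This is the tool used for fully anisotropic elastodynamics in \cite{CNO,HNZ}, where the medium is piecewise constant or piecewise analytic.

\subsubsection*{Scalar equations}
Without analyticity, the basic results are those of A.~P.~Calder\'on \cite{C58} for simple characteristics and of L.~H\"ormander for strongly pseudo-convex hypersurfaces (\cite[Chapter 8]{H63}, \cite[Chapter 28]{H4}). The counterexamples of S.~Alinhac and M.~S.~Baouendi \cite{A,AB} show that pseudo-convexity cannot be dropped, even for the wave operator. When the coefficients do not depend on time, or depend on it analytically, pseudo-convexity is needed only at zero time frequency. This is due to D.~Tataru \cite{T}, with extensions in \cite{H97,RZ}.

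\subsubsection*{Systems}
The isotropic Maxwell and Lam\'e systems reduce to weakly coupled scalar wave equations, and they were treated in that way by M.~Eller, V.~Isakov, G.~Nakamura and D.~Tataru \cite{EINT}. For anisotropic Maxwell equations, see \cite{E} and, in the time-harmonic case, \cite{EY}. A general system has no such reduction. One can multiply by the cofactor matrix and apply the scalar theory to $p$, but this fails at the multiple zeros of $p$. These may be real, as on the optic axes of a crystal and the acoustic axes of a solid, or complex. Multiple complex characteristics are responsible for the elliptic counterexamples of A.~Pli\'s \cite{P}.

\subsubsection*{The ill-posed characteristic problem}
A.~D.~Ionescu and S.~Klainerman \cite{IK} proved that a scalar wave in the space-like region between two intersecting light cones is determined by its values on the cones. N.~Lerner \cite{L} proved the local statement for any Lorentzian metric of class $C^1$. For systems, this problem runs into the same multiple zeros.

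\subsection{A model problem}
\subsubsection*{Elastic waves}
Write $x=(t,y)\in\R\times\R^3$ and consider
\[
\mathscr Eu=\p_t(\rho\,\p_tu)-\dv(\mathsf C\nabla u).
\]
The density $\rho>0$ and the stiffness tensor $\mathsf C$ are real and locally Lipschitz. We assume that $\mathsf C_{ijkl}=\mathsf C_{jikl}=\mathsf C_{klij}$ and that $\mathsf C$ is positive definite on symmetric matrices. The wave speeds $c_1(\nu)\ge c_2(\nu)\ge c_3(\nu)$ at $x_0$ are the square roots of the eigenvalues of the matrix $\rho^{-1}\sum_{j,l}\mathsf C_{ijkl}\nu_j\nu_l$. We say that a hypersurface moves at speed $c>0$ in the direction $\nu\in\mathbb S^2$ when its conormal at $x_0$ is proportional to $(-c,\nu)$.

\begin{theorem}\label{thm:elastic}
Let $u$ be of class $H^1$ near $x_0$.

\noindent{\rm(i)} Assume that $\rho,\mathsf C$ do not depend on $t$ and that $\mathscr Eu=0$. If $u$ vanishes on one side of a $C^2$ hypersurface through $x_0$ which moves in the direction $\nu$ at a speed $c\in(c_2(\nu),c_1(\nu))$, then $u=0$ near $x_0$.

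\noindent{\rm(ii)} Let $\rho,\mathsf C$ depend on $(t,y)$ and assume only $|\mathscr Eu|\le C(|u|+|\nabla_{t,y}u|)$. Let $\phi_1,\phi_2$ be $C^2$ functions vanishing at $x_0$. Suppose that $d\phi_1(x_0)$ is a non-zero multiple of $(-c_1(\nu),\nu)$, that $c_1(\nu)>c_2(\nu)$, and that $\p_t\phi_2+\nabla c_1(\nu)\cdot\nabla_y\phi_2\neq0$ at $x_0$. If $u$ is supported in $\{\phi_1\ge0,\ \phi_2\ge0\}$, then $u=0$ near $x_0$.
\end{theorem}

\subsubsection*{Comments}
Part (i) says that no elastic wave, however smooth, has a front travelling at an intersonic speed. The theorem requires no material symmetry and no genericity, and the two shear speeds may coincide on an arbitrary set.

Our method does not reach hypersurfaces slower than $c_2$, in particular those at rest. It therefore gives neither approximate controllability nor unique continuation for the static system.

\subsection{Statement of our results}
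We call a Hermitian matrix \emph{Lorentzian} if it is invertible and has either at most one negative eigenvalue or at most one positive eigenvalue. A covector $\xi\in\R^n\setminus\{0\}$ is \emph{glancing} for $N$ at $x_0$ if there is $w\in\C^m\setminus\{0\}$ with
\begin{equation}\label{glancing}
L(x_0,\xi)w=0,\qquad \ps{L(x_0,N)w}{w}=0.
\end{equation}
This means that some plane wave of frequency $\xi$ carries no energy through the hypersurface.

We write $H_pa=\{p,a\}=\p_\xi p\cdot\p_xa-\p_xp\cdot\p_\xi a$. Then $H_p^2\psi$ is a homogeneous polynomial of degree $2m-2$ in $\xi$ with locally bounded coefficients, and our pseudo-convexity condition is
\begin{equation}\label{pc}
\elim_{x\to x_0}\,H_p^2\psi(x,\xi)<0.
\end{equation}
For $C^1$ coefficients it reads $H_p^2\psi(x_0,\xi)<0$.

\begin{theorem}\label{thm:main}
Assume that $L(x_0,N)$ is Lorentzian and that \eqref{pc} holds for every glancing $\xi$. Then \eqref{uc} holds for every solution of \eqref{ineq}.
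\end{theorem}

\begin{theorem}\label{thm:static}
Write $x=(t,y)$ and let $\xi_t$ be the variable dual to $t$. Assume that the $A_j$ and a bounded measurable matrix $V$ depend only on $y$, that $L(x_0,N)$ is Lorentzian, and that \eqref{pc} holds for every glancing $\xi$ with $\xi_t=0$. Then \eqref{uc} holds for every $L^2_{loc}$ solution of $Lu+Vu=0$.
\end{theorem}

Some restriction on the signature is necessary. The examples of \cite{P} give first-order elliptic systems $P$ without Cauchy uniqueness, and the system $\bigl(\begin{smallmatrix}0&P^*\\P&0\end{smallmatrix}\bigr)$ is then symmetric and has no glancing covector.

We turn to characteristic hypersurfaces. A covector $N\ne0$ is \emph{fast} at $x$ if $L(x,N)$ is semi-definite with a one-dimensional kernel $\C v$, $|v|=1$. Its \emph{ray vector} $X\in\R^n$ is defined by
\[
X\cdot\eta=\ps{L(x,\eta)v}{v},\qquad\eta\in\R^n.
\]
We shall use two conditions, the second of which implies the first:
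\begin{align}
\xi\in\R^n\setminus\{0\},\ L(x,\xi)v=0\quad&\Longrightarrow\quad\ker L(x,\xi)=\C v,\label{R}\\
\xi\in\R^n,\ L(x,\xi)v=0\quad&\Longrightarrow\quad\xi\in\R N.\label{R+}
\end{align}
Condition \eqref{R} says that the polarization $v$ does not occur at a multiple characteristic, so that the ray is not conically refracted. We show in Section \ref{sec:ex} that \eqref{R+} is automatic in elasticity, crystal optics and magnetohydrodynamics.

\begin{theorem}\label{thm:corner}
Let $\phi_1,\phi_2$ be real $C^2$ functions vanishing at $x_0$. Assume that $d\phi_1(x_0)$ is fast at $x_0$ and satisfies \eqref{R}, and that $X\cdot d\phi_2(x_0)\neq0$. Set $\Omega=\{\phi_1>0,\ \phi_2>0\}$.

\noindent{\rm(i)} A solution of \eqref{ineq} supported in $\{\phi_1\ge0,\ \phi_2\ge0\}$ vanishes near $x_0$.

\noindent{\rm(ii)} If $u\in H^1(\Omega)$ satisfies $|Lu|\le C|u|$ in $\Omega$ and, near $x_0$,
\[
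L(x,d\phi_j(x))u=0\quad\text{on }\p\Omega\cap\{\phi_j=0\},\qquad j=1,2,
\]
then $u$ vanishes near $x_0$.
\end{theorem}

The ill-posed characteristic problem is the case where the two faces are the future and past fastest fronts issued from a space-like edge, on the same side of it. For smooth coefficients the zeros also propagate along the front.

\begin{theorem}\label{thm:rays}
Let the $A_j$ and $\phi$ be smooth, and assume that $d\phi(x)$ is fast and satisfies \eqref{R+} at every $x\in\cU$. If a solution of \eqref{ineq} vanishes in $\{\phi<0\}$, then $\supp u\cap\{\phi=0\}$ is a union of maximal integral curves of $X$.
\end{theorem}

For related scalar results, see \cite{LR} and, with analytic coefficients, \cite[Section 8.6]{H1}. Our last result shows that simplicity of the fronts is not enough in Theorems \ref{thm:corner} and \ref{thm:rays}.

\begin{theorem}\label{thm:counter}
In $\R^4$ with coordinates $(t,x,y,z)$, let
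\[
M=\begin{pmatrix}\p_t+\p_x+(x-t)\p_z&\p_y\\ \p_y&\p_t-\p_x+(x+t)\p_z\end{pmatrix}.
\]
In a neighborhood of the origin there are a smooth complex matrix $V$ and a smooth $\C^2$-valued function $u$ such that $Mu+Vu=0$ and $\supp u=\{x\ge|t|\}$.
\end{theorem}

This system is symmetric hyperbolic. For $L=-iM$, the normal matrices of the hyperplanes $x+t=0$ and $x-t=0$ are $\diag(2,0)$ and $\diag(0,-2)$. Thus all the hypotheses of Theorem \ref{thm:corner} hold except \eqref{R}, which fails because $L(0,dz)=0$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of a Carleman estimate}
We shall split the frequencies into two classes. Away from the complex and the glancing characteristics, we use the energy identity of the system, which does not see multiplicities. Near them we use the determinant, and the Lorentzian signature will guarantee that its complex zeros are simple.

From now on $x_0=0$ unless otherwise stated, $\B_\ell$ is the open ball of radius $\ell$ centered at $0$, and $\norm\cdot$ is the $L^2(\R^n)$ norm. Scalar products are linear in the first argument.

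\subsection{The signature condition}
The first lemma is a classical fact about indefinite scalar products, going back to Pontryagin (see \cite{GLR}).

\begin{lemma}\label{lem:simple}
Let $H$ be Hermitian and $J$ Lorentzian. Every non-real root of the polynomial $z\mapsto\det(H+zJ)$ is simple.
\end{lemma}

\begin{proof}
The matrix $T=J^{-1}H$ is symmetric for the form $[v,w]=\ps{Jv}{w}$. The multiplicity of a root $z$ is the dimension of $E=\ker(T+z)^m$. If $z\notin\R$, then $T+\bar z$ is invertible on $E$, so that any $w\in E$ can be written $(T+\bar z)^mw'$. For $v\in E$ we get
\[
[v,w]=[(T+z)^mv,w']=0.
\]
The form therefore vanishes on $E$. It is definite on some hyperplane, hence $\dim E\le1$.
\end{proof}

\begin{lemma}\label{lem:adj}
Let $H,J$ be Hermitian. If $\ker H=\C w$ with $|w|=1$, then
\[
\frac d{dz}\det(H+zJ)\Big|_{z=0}=c\,\ps{Jw}{w},
\]
where $c\neq0$ is the product of the non-zero eigenvalues of $H$. If $\dim\ker H\ge2$, the derivative is zero.
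\end{lemma}

\begin{proof}
The derivative is $\tr(J\adj H)$. Diagonalizing $H$ shows that $\adj H=c\,ww^*$ in the first case and $\adj H=0$ in the second.
\end{proof}

\subsection{Commutators}
We write $\Xi=(\xi,\tau)\in\R^{n+1}$ and, for $\tau\ge1$,
\[
\D=(D,\tau),\qquad\Lambda=(|D|^2+\tau^2)^{1/2}.
\]
In differential operators the coefficients are always placed on the left. A \emph{multiplier} is a smooth function on $\R^{n+1}\setminus\{0\}$ which is homogeneous of degree $0$.

\begin{lemma}\label{lem:comm}
Let $a$ be bounded and Lipschitz and let $b$ be a multiplier. The operators $\tau[a,b(\D)]$ and $[a,b(\D)]D_j$ are bounded on $L^2$, uniformly for $\tau\ge1$.
\end{lemma}

\begin{proof}
We use Calder\'on's commutator theorem in the form due to Coifman and Meyer \cite{CM}: for $q\in S^1_{1,0}$, the commutator $[a,q(D)]$ is bounded on $L^2$, uniformly when $q$ stays in a bounded subset of $S^1_{1,0}$. If $q$ is $\tau b$ or $\xi_jb$, the symbols $\xi\mapsto q(\xi,\tau)-q(0,\tau)$, $\tau\ge1$, form such a subset. It remains to write $[a,b(\D)]D_j=[a,b(\D)D_j]-b(\D)[a,D_j]$.
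\end{proof}

The next lemma is an instance of the calculus of differential quadratic forms in \cite[Section 8.2]{H63}.

\begin{lemma}\label{lem:forms}
Let $r(x,\Xi)$ and $s(x,\Xi)$ be real polynomials in $\Xi$, homogeneous of degrees $m$ and $m-1$, with bounded Lipschitz coefficients. There are real functions $g_{\gamma\gamma'}\in L^\infty$, $|\gamma|=|\gamma'|=m-1$, such that for $z\in\mathscr S(\R^n;\C^m)$
\[
2\im\ps{r(x,\D)z}{s(x,\D)z}=\sum\ps{g_{\gamma\gamma'}\D^\gamma z}{\D^{\gamma'}z},
\]
and
\begin{equation}\label{g}
g(x,\Xi):=\sum g_{\gamma\gamma'}(x)\,\Xi^{\gamma+\gamma'}=\sum_{1\le k\le n}\p_{x_k}\bigl(s\,\p_{\xi_k}r-r\,\p_{\xi_k}s\bigr).
\end{equation}
\end{lemma}

\begin{proof}
To a polynomial $F=\sum F_{\gamma\gamma'}\Xi^\gamma\Theta^{\gamma'}$ we associate $F[z]=\sum F_{\gamma\gamma'}\D^\gamma z\cdot\overline{\D^{\gamma'}z}$. Then $((\Xi_k-\Theta_k)F)[z]$ equals $D_k(F[z])$ for $k\le n$, and it vanishes for $k=n+1$.

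By bilinearity we may take $r=a(x)\Xi^\alpha$ and $s=b(x)\Xi^{\alpha'}$. We have
\[
2i\im\ps{r(x,\D)z}{s(x,\D)z}=\int ab\,F[z]\,dx,\qquad F=\Xi^\alpha\Theta^{\alpha'}-\Xi^{\alpha'}\Theta^\alpha.
\]
One passes from the first monomial of $F$ to the second in $2m-1$ steps, by changing alternately a factor $\Xi_k$ of $\Xi^\alpha$ into $\Theta_k$ and a factor $\Theta_k$ of $\Theta^{\alpha'}$ into $\Xi_k$. Hence $F=\sum_{k\le n+1}(\Xi_k-\Theta_k)G_k$, with $G_k$ real and of bidegree $(m-1,m-1)$. Differentiating in $\Xi_k$ gives
\[
G_k(\Xi,\Xi)=\Xi^{\alpha'}\p_{\Xi_k}\Xi^\alpha-\Xi^\alpha\p_{\Xi_k}\Xi^{\alpha'}.
\]
An integration by parts yields $\int ab\,F[z]=i\sum_{k\le n}\int\p_{x_k}(ab)\,G_k[z]$, and both formulas follow.
\end{proof}

\subsection{The estimate}
Let $A_1,\dots,A_n,J$ be bounded Lipschitz Hermitian matrices on $\R^n$. Matrices defined only near $0$ will be extended by means of a cutoff. We set
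\begin{equation}\label{calL}
\cL(x,\Xi)=\sum_jA_j(x)\xi_j-i\tau J(x),\qquad\det\cL(x,\Xi)=r(x,\Xi)-i\tau s(x,\Xi),
\end{equation}
and $\cL=\cL(x,\D)$. The determinant is real at $\tau=0$, so that $r,s$ are real polynomials as in Lemma \ref{lem:forms}.

Let $\mathbb S_+=\{|\Xi|=1,\ \tau\ge0\}$. We denote by $\cK$ the compact set of the $\Xi\in\mathbb S_+$ for which some unit vector $w$ satisfies
\[
\cL(0,\Xi)w=0,\qquad\ps{J(0)w}{w}=0.
\]
Note that
\begin{equation}\label{rs}
r(0,\Xi)=s(0,\Xi)=0\qquad\text{for }\Xi\in\cK.
\end{equation}
This is clear for $\tau>0$, and it follows from Lemma \ref{lem:adj} for $\tau=0$. Finally we put
\[
\beta(\Xi)=\elim_{x\to0}\,\{r,s\}(x,\Xi).
\]
This function is continuous, since $\{r,s\}$ is a polynomial in $\Xi$ with bounded coefficients.

\begin{prop}\label{prop:carleman}
Let $\Gamma\subset\mathbb S_+$ be compact and assume that $\beta<0$ on $\cK\cap\Gamma$. There are constants $\ell,C,\tau_1>0$ and a multiplier $\chi_0$ vanishing near $\Gamma$ such that
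\begin{equation}\label{carleman}
\norm w\le C\tau^{-1/2}\norm{\cL w}+2\norm{\chi_0(\D)w}
\end{equation}
for all $\tau\ge\tau_1$ and all $w\in L^2$ with compact support in $\B_\ell$ and $\cL w\in L^2$.
\end{prop}

\begin{proof}
By Friedrichs' lemma, the regularizations of $w$ converge to $w$ in the graph norm of $\cL$. We may thus assume $w\in C_c^\infty(\B_\ell)$. Put $\cN=\norm{\cL w}+\norm w$. Lemma \ref{lem:comm} gives, for each multiplier $b$,
\begin{equation}\label{mult}
\norm{\cL\,b(\D)w}\le C_b\,\cN.
\end{equation}

We claim that for each $\Xi_0\in\Gamma$ there are $\ell,\epsilon>0$ with the following property. If $\chi$ is a multiplier supported in the cone $|\Xi/|\Xi|-\Xi_0|<\epsilon$, then $f=\chi(\D)w$ satisfies
\begin{equation}\label{local}
\tau^{1/2}\norm f\le C_\chi\,\cN,\qquad\tau\ge1.
\end{equation}
Given the claim, we choose finitely many such multipliers $\chi_1,\dots,\chi_q$ whose sum is $1$ near $\Gamma$. We take the smallest of the radii and set $\chi_0=1-\sum_{l\ge1}\chi_l$. Then $\norm w\le\norm{\chi_0(\D)w}+C\tau^{-1/2}\cN$, which gives \eqref{carleman} for large $\tau$.

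In the proof of the claim, the constants $c,C_0,C_1$ do not depend on $\epsilon$ or $\chi$. We use two elementary facts. First, by Plancherel's formula,
\begin{equation}\label{freeze}
\norm{(\Lambda^{-1}\D)^\gamma f-\Xi_0^\gamma f}\le|\gamma|\,\epsilon\,\norm f.
\end{equation}
Secondly, let $\theta\in C_c^\infty(\B_{2\ell})$ be equal to $1$ on $\B_\ell$. Then $(1-\theta)f=[\chi(\D),\theta]w$ has norm at most $C_\chi\tau^{-1}\norm w$. Hence, if $Q$ is a bounded measurable Hermitian matrix,
\begin{equation}\label{positive}
Q\ge c\ \text{ a.e. in }\B_{2\ell}\quad\Longrightarrow\quad\ps{Qf}{f}\ge c\norm f^2-C_\chi\tau^{-2}\norm w^2.
\end{equation}

\smallskip\noindent$\bullet$ \emph{Assume that $\Xi_0\notin\cK$.}
The form $\ps{J(0)\cdot}{\cdot}$ has no zero on the unit sphere of $\ker\cL(0,\Xi_0)$, which is connected or empty. So it has a constant sign $\sigma=\pm1$ there. By compactness we can choose $C_0$ large and then $c,\ell>0$ so that
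\[
\sigma J(x)+C_0\,\cL(x,\Xi_0)^*\cL(x,\Xi_0)\ge c\qquad\text{in }\B_{2\ell}.
\]
Since the $A_j$ are Hermitian, we have the energy identity
\[
\im\ps{\cL f}{f}=-\tau\ps{Jf}{f}+\frac12\sum_j\ps{(\p_jA_j)f}{f}.
\]
With \eqref{mult} it gives $|\ps{Jf}{f}|\le C_\chi\tau^{-1}\cN\norm f$. Next, \eqref{freeze} and \eqref{mult} with $b=\tau|\Xi|^{-1}\chi$ give
\[
\norm{\cL(x,\Xi_0)f}\le\norm{\cL\Lambda^{-1}f}+C_1\epsilon\norm f\le C_\chi\tau^{-1}\cN+C_1\epsilon\norm f.
\]
From \eqref{positive} we now get
\[
c\norm f^2\le C_\chi\tau^{-1}\cN\norm f+2C_0C_1^2\epsilon^2\norm f^2+C_\chi\tau^{-2}\cN^2.
\]
For small $\epsilon$ this yields $\tau\norm f\le C_\chi\cN$, which is stronger than \eqref{local}.

\smallskip\noindent$\bullet$ \emph{Assume that $\Xi_0\in\cK$.}
Let $z=\Lambda^{1-m}f$ and $P=r(x,\D)-i\tau s(x,\D)$. Write $\adj\cL(x,\Xi)=\sum_{|\gamma|=m-1}M_\gamma(x)\Xi^\gamma$. As the coefficients stand on the left, the identity $(\adj\cL)\cL=(\det\cL)I$ between symbols gives exactly
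\[
Pz=\sum_{|\gamma|=m-1}M_\gamma(x)\,\cL(\D^\gamma z).
\]
Each $\D^\gamma z$ is obtained by applying a multiplier to $w$. Thus $\norm{Pz}\le C_\chi\cN$ by \eqref{mult}.

Expanding \eqref{g}, we see that $g-\{r,s\}$ is a combination of $r$ and $s$ with coefficients bounded in $x$. By \eqref{rs} and the hypothesis $\beta(\Xi_0)<0$, there are $c,\ell>0$ such that $-g(x,\Xi_0)\ge c$ almost everywhere in $\B_{2\ell}$. Lemma \ref{lem:forms}, \eqref{freeze} and \eqref{positive} then give
\begin{align*}
\tau^{-1}\norm{Pz}^2&\ge-2\im\ps{r(x,\D)z}{s(x,\D)z}\\
&\ge-\ps{g(x,\Xi_0)f}{f}-C_1\epsilon\norm f^2\ge(c-C_1\epsilon)\norm f^2-C_\chi\tau^{-2}\norm w^2.
\end{align*}
For small $\epsilon$ this proves \eqref{local}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorems \ref{thm:main} and \ref{thm:static}}

\subsection{Choosing the weight}
For a smooth real function $\phi$, the conjugated operator $e^{-\tau\phi}Le^{\tau\phi}$ has the form \eqref{calL}, with
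\begin{equation}\label{conj}
J(x)=L(x,d\phi(x)),\qquad r-i\tau s=p(x,\xi-i\tau d\phi(x)).
\end{equation}
We take $\Gamma=\mathbb S_+$ for Theorem \ref{thm:main}, and $\Gamma=\mathbb S_+\cap\{\xi_t=0\}$ for Theorem \ref{thm:static}.

\begin{lemma}\label{lem:weight}
Under the hypotheses of either theorem, there are $\delta>0$ and a real quadratic polynomial $\phi$, with $\phi(0)=0$ and $d\phi(0)=N$, such that $\beta<0$ on $\cK\cap\Gamma$ and
\begin{equation}\label{convex}
\phi(x)\ge\delta|x|^2\qquad\text{for $x$ near $0$ with }\psi(x)\ge0.
\end{equation}
\end{lemma}

\begin{proof}
Let $d\phi(0)=N$. The set $\cK$ then depends only on $N$. Computing the bracket $\{r-i\tau s,r+i\tau s\}=2i\tau\{r,s\}$ from \eqref{conj}, we find
\[
\{r,s\}=\tau^{-1}\im\bigl(\p_\xi p\cdot\overline{\p_xp}\bigr)+\phi''\bigl(\p_\xi p,\overline{\p_\xi p}\bigr),
\]
where the derivatives of $p$ are taken at $(x,\xi-i\tau d\phi(x))$. The first term is a polynomial in $(\xi,\tau,d\phi(x))$ with bounded coefficients. Consequently
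\[
\beta(\Xi)=\beta_0(\Xi)+\phi''(0)(Z,\bar Z),\qquad Z=\p_\xi p(0,\xi-i\tau N),
\]
where $\beta_0$ is continuous and depends on $\phi$ only through $N$. Put $\beta_\psi=\beta_0+\psi''(0)(Z,\bar Z)$. At $\tau=0$ we have $r=p$ and $s=H_p\phi$, so that $\beta_\psi(\xi,0)$ is the left-hand side of \eqref{pc}.

We choose
\[
\phi(x)=N\cdot x+\tfrac12\psi''(0)(x,x)-\mu(N\cdot x)^2+2\delta|x|^2,
\]
which gives $\beta=\beta_\psi-2\mu|N\cdot Z|^2+4\delta|Z|^2$. Let $(\xi,\tau)\in\cK\cap\Gamma$. If $\tau>0$, then $-i\tau$ is a non-real root of $z\mapsto p(0,\xi+zN)$, and Lemma \ref{lem:simple} gives $N\cdot Z\ne0$. If $\tau=0$, then $\xi$ is glancing, and $\beta_\psi<0$ by hypothesis. By compactness, $\beta<0$ on $\cK\cap\Gamma$ when $\mu$ is large and then $\delta$ is small.

Finally $\phi=\psi-\mu\psi^2+2\delta|x|^2+o(|x|^2)$, which implies \eqref{convex}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
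Since $\Gamma=\mathbb S_+$, the last term in \eqref{carleman} is absent. We decrease $\ell$ so that \eqref{convex} holds on $\supp u\cap\B_\ell$. Let $\theta\in C_c^\infty(\B_\ell)$ be equal to $1$ on $\B_{\ell/2}$ and let $w=e^{-\tau\phi}\theta u$. By \eqref{ineq},
\[
\norm{\cL w}=\norm{e^{-\tau\phi}L(\theta u)}\le C\norm w+Ce^{-\tau\delta\ell^2/4}.
\]
For large $\tau$, \eqref{carleman} gives $\norm w\le Ce^{-\tau\delta\ell^2/4}$. Letting $\tau\to\infty$, we conclude that $\theta u=0$ in the neighborhood $\{\phi<\delta\ell^2/4\}$ of $0$.\qed

\subsection{Proof of Theorem \ref{thm:static}}
We use Tataru's Gaussian regularization $E=\exp(-\epsilon D_t^2/2\tau)$, following \cite{T,H97}. It commutes with functions of $y$, and $Et=(t+i\epsilon\tau^{-1}D_t)E$. As $\phi$ is quadratic, $a=\p_td\phi$ is a constant covector and $J(t,y)=J(0,y)+tL(y,a)$. Therefore
\[
E(\cL+V)=(\cL_\epsilon+V)E,\qquad\cL_\epsilon=\cL+\epsilon L(y,a)D_t.
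\]
The operator $\cL_\epsilon$ is again of the form \eqref{calL}. The set $\cK\cap\Gamma$ does not depend on $\epsilon$, and $\beta$ changes by $O(\epsilon)$ uniformly on $\mathbb S_+$. We fix $\epsilon>0$ so small that Proposition \ref{prop:carleman} applies to $\cL_\epsilon$, and we decrease $\ell$ as before.

Let $\theta\in C_c^\infty(\B_{\ell/4})$ be equal to $1$ near $0$, and set $f=\theta u$, $W=E(e^{-\tau\phi}f)$. By \eqref{convex}, $\norm{e^{-\tau\phi}f}\le\norm f$. For some $c>0$, the three quantities
\[
\norm{(\cL_\epsilon+V)W},\qquad\norm W_{L^2(|t|\ge\ell/2)},\qquad\norm{\chi_0(\D)W}
\]
are $O(e^{-c\tau})$. The first one equals $\norm{Ee^{-\tau\phi}[L,\theta]u}$, and we use \eqref{convex}. For the second one, $E$ is the convolution in $t$ with a Gaussian of variance $\epsilon/\tau$. For the third one, $|\xi_t|\ge c'\tau$ on $\supp\chi_0\cap\{\tau>0\}$, with $c'>0$.

Take $\vartheta\in C_c^\infty(-3\ell/4,3\ell/4)$ equal to $1$ on $[-\ell/2,\ell/2]$. The function $\vartheta(t)W$ is supported in $\B_\ell$, and \eqref{carleman} for $\cL_\epsilon$ gives $\norm W\le C\tau^{-1/2}\norm W+Ce^{-c\tau}$. Hence $\norm W=O(e^{-c\tau})$.

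Let $h$ have its Fourier transform in $C_c^\infty$, and consider
\[
G(\tau)=\ps{e^{-\tau\phi}f}{h},\qquad\tau\in\C.
\]
This is an entire function of exponential type, bounded on the imaginary axis. For real $\tau\ge1$ we have $G(\tau)=\ps{W}{E^{-1}h}=O(e^{-c\tau})$. The Phragm\'en--Lindel\"of theorem in two quadrants gives $|G(\tau)|\le Ce^{-c\re\tau}$ for $\re\tau\ge0$. Now $G$ is the Laplace transform of the image of the measure $f\cdot\bar h\,dx$ under $\phi$. By the Paley--Wiener theorem, this image is supported in $[c,\infty)$. Thus $\ps{k(\phi)f}{h}=0$ for all $k\in C_c^\infty(-\infty,c)$. The functions $h$ are dense in $L^2$, so that $f=0$ in $\{\phi<c\}$.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Characteristic hypersurfaces}

\subsection{Corners}
A small tilt turns a fast covector into one with a Lorentzian normal matrix. We shall then bend the tilted hypersurface around the corner. The bending, and the extension by zero used for part (ii), are the devices applied to the scalar wave equation in \cite{L}.

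\begin{proof}[Proof of Theorem \ref{thm:corner}]
Put $N_j=d\phi_j(0)$. Replacing $L$ by $-L$ if needed, we assume $L(0,N_1)\ge0$. For small $\epsilon>0$ let $N^\epsilon=N_1+\epsilon N_2$. The matrix $L(0,N^\epsilon)$ has $m-1$ positive eigenvalues, and its remaining eigenvalue is $\epsilon X\cdot N_2+O(\epsilon^2)\neq0$. It is therefore Lorentzian.

We claim that, for small $\epsilon$, all unit vectors $\xi,w$ which satisfy \eqref{glancing} for $N^\epsilon$ also satisfy
\begin{equation}\label{claim}
\ker L(0,\xi)=\C w,\qquad\ps{L(0,N_2)w}{w}\ne0.
\end{equation}
Otherwise we take a sequence of counterexamples with $\epsilon\to0$, converging to some $(\xi,w)$. In the limit $L(0,\xi)w=0$ and $\ps{L(0,N_1)w}{w}=0$. Semi-definiteness forces $w\in\C v$. Moreover, either $\dim\ker L(0,\xi)\ge2$, which contradicts \eqref{R}, or $\ps{L(0,N_2)w}{w}=0$, which contradicts $X\cdot N_2\ne0$.

Fix such an $\epsilon$. By \eqref{claim} and Lemma \ref{lem:adj}, $H_p\phi_2(0,\xi)=\p_\xi p(0,\xi)\cdot N_2$ has no zero on the compact set of unit glancing covectors. Let
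\[
\psi=\phi_1+\epsilon\phi_2-\kappa\phi_2^2.
\]
Then $d\psi(0)=N^\epsilon$ and
\[
H_p^2\psi=H_p^2(\phi_1+\epsilon\phi_2)-2\kappa(H_p\phi_2)^2-2\kappa\phi_2H_p^2\phi_2.
\]
The last term tends to $0$ as $x\to0$. So \eqref{pc} holds at all glancing covectors when $\kappa$ is large. Furthermore, $\psi\ge0$ wherever $\phi_1\ge0$ and $0\le\phi_2\le\epsilon/\kappa$. Hence $u=0$ in $\{\psi<0\}$ near $0$, and Theorem \ref{thm:main} proves (i).

For (ii), note that $X\cdot N_1=0\ne X\cdot N_2$. The two faces are thus transversal and $\Omega$ is Lipschitz near $0$. Let $\tilde u$ be the extension of $u$ by zero. By Green's formula, $L\tilde u$ is the extension of $Lu$ by zero plus a simple layer on each face, with density $-i|d\phi_j|^{-1}L(x,d\phi_j)u$. These densities vanish, so that (i) applies to $\tilde u$.
\end{proof}

\subsection{Rays}
We use a theorem of J.-M.~Bony \cite{B}. Let $F_0$ be a closed subset of a manifold and let $X$ be a Lipschitz vector field. Assume that $Xh(x_0)=0$ whenever $h$ is smooth and $h|_{F_0}$ has a local minimum at $x_0\in F_0$. Then every integral curve of $X$ which meets $F_0$ is contained in $F_0$.

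\begin{proof}[Proof of Theorem \ref{thm:rays}]
The field $X$ is smooth and $X\phi=0$. Put $F=\supp u$ and $F_0=F\cap\{\phi=0\}$. Fix $x_0\in F_0$ and let $N=d\phi(x_0)$. We may assume that $L(x,d\phi(x))\ge0$ near $x_0$.

Near $(x_0,N)$ the lowest eigenvalue $\lambda(x,\xi)$ of $L(x,\xi)$ is simple and smooth, and $p=e\lambda$ with $e>0$. If $w=w(x,\xi)$ is a unit eigenvector for $\lambda$, then
\[
H_\lambda\phi=\ps{L(x,d\phi(x))w}{w}\ge0.
\]
We first show that, near $(x_0,N)$,
\begin{equation}\label{gronwall}
|H_\lambda^2\phi|\le C_1H_\lambda\phi\qquad\text{on }\{\lambda=0\}.
\end{equation}
Let $\mathcal Z=\{(x,\sigma d\phi(x)):\sigma>0\}$ and $\varrho=\operatorname{dist}(\xi,\R\,d\phi(x))$. The manifold $\mathcal Z$ is a union of Lagrangian graphs contained in $\{\lambda=0\}$, so that $H_\lambda$ is tangent to it. The non-negative function $H_\lambda\phi$ vanishes on $\mathcal Z$, hence it vanishes there to second order. By tangency the same is true of $H_\lambda^2\phi$, that is, $|H_\lambda^2\phi|\le C\varrho^2$.

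On $\{\lambda=0\}$, write $w=\alpha v(x)+w'$ with $w'\perp v(x)$ and $|\alpha|\ge1/2$. Then $H_\lambda\phi\ge c|w'|^2$. By \eqref{R+} and the equation $L(x,\xi)w=0$, we also have $c\varrho\le|L(x,\xi)v(x)|\le C|w'|$. This proves \eqref{gronwall}.

Suppose now that $h|_{F_0}$ has a local minimum $h(x_0)=0$ and that $Xh(x_0)\neq0$. Adding $|x-x_0|^2$ to $h$, we make the minimum strict. Let $k=h-\kappa h^2$. Since $H_\lambda h(x_0,N)=Xh(x_0)$, we have for large $\kappa$
\begin{equation}\label{kneg}
C_1|H_\lambda k|+H_\lambda^2k<0\qquad\text{near }(x_0,N).
\end{equation}
Choose a closed ball $K$ centered at $x_0$ such that $k>0$ on $(F_0\cap K)\setminus\{x_0\}$. For $\epsilon>0$, let $x_\epsilon$ minimize $\psi_\epsilon=\phi+\epsilon k$ on $F\cap K$. From $\psi_\epsilon(x_\epsilon)\le0$ and $\phi\ge0$ on $F$, we get $\phi(x_\epsilon)=O(\epsilon)$ and $k(x_\epsilon)\le0$. It follows that $x_\epsilon\to x_0$ as $\epsilon\to0$.

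As in the previous proof, $L(x_\epsilon,d\psi_\epsilon(x_\epsilon))$ is Lorentzian for small $\epsilon$. The same compactness argument, now with \eqref{R+}, shows that the glancing covectors of length $|N|$ for $d\psi_\epsilon(x_\epsilon)$ accumulate only at $\pm N$. Since $H_p^2\psi_\epsilon$ is even in $\xi$, it suffices to consider those near $N$. There $\lambda=0$ and $H_\lambda\psi_\epsilon=0$, so that $H_\lambda\phi=-\epsilon H_\lambda k$. By \eqref{gronwall} and \eqref{kneg},
\[
H_p^2\psi_\epsilon=e^2H_\lambda^2\psi_\epsilon\le\epsilon\,e^2\bigl(C_1|H_\lambda k|+H_\lambda^2k\bigr)<0.
\]
Near $x_\epsilon$, the function $u$ vanishes in $\{\psi_\epsilon<\psi_\epsilon(x_\epsilon)\}$. Theorem \ref{thm:main} gives $x_\epsilon\notin F$, a contradiction. Hence $Xh(x_0)=0$, and Bony's theorem applies.
\end{proof}

\subsection{A counterexample}
We glue a sequence of exact solutions of increasing frequency, following the method of Pli\'s and Cohen (see \cite{P} and \cite[Section 8.9]{H63}).

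\begin{proof}[Proof of Theorem \ref{thm:counter}]
\emph{Reduction.} In the wedge $\{x>|t|\}$, put $\rho=(x^2-t^2)^{1/2}$ and
\[
T_1=\diag\bigl((x-t)^{-1/2},(x+t)^{-1/2}\bigr),\qquad T_2=\diag\bigl((x+t)^{-1/2},(x-t)^{-1/2}\bigr).
\]
We have $(\p_t\pm\p_x)(x\mp t)=0$ and $(\p_t\pm\p_x)\rho=\pm(x\mp t)/\rho$. For $h=h(\rho,y,z)$ this gives
\begin{equation}\label{reduced}
M(T_1h)=T_2\mathcal Mh,\qquad\mathcal M=\begin{pmatrix}\p_\rho+\rho\p_z&\p_y\\ \p_y&-\p_\rho+\rho\p_z\end{pmatrix}.
\end{equation}

\emph{Exact solutions.} Let $\sigma=12/13$ and, for large integers $k$, let $J_k=[\frac1{k+1},\frac1k]$ and $I_k=J_k\cup J_{k-1}$. The function
\[
h_k=e^{i(k^4y-\sigma k^5z)}\,e^{a_k(\rho)}\bigl(e^{-i\vartheta_k(\rho)/2},\,e^{i\vartheta_k(\rho)/2}\bigr)
\]
solves $\mathcal Mh_k=0$ for $\rho\in I_k$, provided that the real functions $a_k,\vartheta_k$ satisfy
\begin{equation}\label{ode}
\vartheta_k'=2k^4(\cos\vartheta_k-\sigma k\rho),\qquad a_k'=k^4\sin\vartheta_k.
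\end{equation}
Put $\vartheta_k^0=\arccos(\sigma k\rho)$. On $I_k$ we have $k\rho=1+O(1/k)$, hence $\sin\vartheta_k^0=\frac5{13}+O(1/k)$ and $(\vartheta_k^0)'=O(k)$. We take $\vartheta_k=\vartheta_k^0$ at the left end of $I_k$. For a large constant $C$, the derivative of $\vartheta_k-\vartheta_k^0$ has the sign $\mp$ at any point where $\vartheta_k-\vartheta_k^0=\pm Ck^{-3}$. Therefore $|\vartheta_k-\vartheta_k^0|\le Ck^{-3}$ on $I_k$, and
\[
a_k'=k^4(1-\sigma^2k^2\rho^2)^{1/2}+O(k).
\]
The derivative of the main term with respect to $k$ is $(\frac{20}{13}-\frac{144}{65})k^3+O(k^2)$. It follows that
\begin{equation}\label{gap}
a_k'\ge k^4/3\ \text{ on }I_k,\qquad a_k'-a_{k+1}'=\tfrac{44}{65}k^3+O(k^2)\ \text{ on }J_k.
\end{equation}
We fix the additive constants recursively, so that $a_k=a_{k+1}$ at the midpoint of $J_k$. For some $c>0$ we then have $a_k\le a_{k+1}-ck$ on the left quarter of $J_k$, and $a_{k+1}\le a_k-ck$ on its right quarter.

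\emph{Gluing.} Let $\chi_k(\rho)$ be smooth, with values in $[0,1]$ and support in the interior of $I_k$. We take it equal to $1$ on $I_k$ outside the left quarter of $J_k$ and the right quarter of $J_{k-1}$, with $\chi_k^{(j)}=O(k^{2j})$. For a large $k_0$ and $0<\rho<1/k_0$, we set
\[
h=\sum_{k\ge k_0}\chi_kh_k,\qquad W=-|h|^{-2}(\mathcal Mh)h^*.
\]
On $J_k$ only the terms of indices $k$ and $k+1$ occur. As $|h_k|=\sqrt2\,e^{a_k}$, the function $h$ can vanish only when $\rho$ is the midpoint of some $J_k$. On the middle half of $J_k$ we have $\mathcal Mh=0$, and we put $W=0$ there. Thus $W$ is smooth and $\mathcal Mh+Wh=0$.

By \eqref{ode}, each derivative of $h_k$ is bounded by $e^{a_k}$ times a power of $k$. On an outer quarter of $J_k$, $|h|$ is comparable to the larger of $e^{a_k},e^{a_{k+1}}$, whereas $\mathcal Mh$ comes from the cutoff of the smaller term. Hence every derivative of $W$ is $O(e^{-ck/2})$ on $J_k$.

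The function equal to $\max(a_k,a_{k+1})$ on $J_k$ is continuous, and by \eqref{gap} its slope on $J_k$ is at least $k^4/3$. It is therefore at most $C-c'k^3$ on $J_k$, with $c'>0$. We conclude that all derivatives of $h$ and $W$ are $O(\rho^j)$ for every $j$, uniformly in $(y,z)$.

For $|t|<x<1/k_0$ we have $x\pm t\ge\rho^2$. All derivatives of $\rho$, $T_1^{\pm1}$ and $T_2$ are thus bounded by powers of $1/\rho$. Consequently $u=T_1h$ and $V=T_2WT_1^{-1}$, extended by zero outside the wedge, are smooth near the origin. They satisfy $Mu+Vu=0$ by \eqref{reduced}, and $u\ne0$ on a dense subset of the wedge.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples and proof of Theorem \ref{thm:elastic}}\label{sec:ex}

\subsection{Static modes}
We write $x=(t,y)$ and $L(x_0,\xi)=A_0\xi_t+A(\eta)$, with $A_0>0$. The speeds $c_1(\nu)\ge c_2(\nu)\ge\cdots$ are the eigenvalues of $A_0^{-1}A(\nu)$.

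\begin{lemma}\label{lem:static}
Assume that static modes carry no energy flux, in the sense that
\begin{equation}\label{S}
\eta\ne0,\ A(\eta)w=0\quad\Longrightarrow\quad\ps{A(\nu)w}{w}=0\ \text{ for all }\nu.
\end{equation}
Let $N=(-c,\nu)$ with $c>0$. If $c_2(\nu)<c<c_1(\nu)$, then $L(x_0,N)$ is Lorentzian and no covector with $\xi_t=0$ is glancing. If $c=c_1(\nu)>c_2(\nu)$, then $N$ is fast, it satisfies \eqref{R+}, and $X$ is a positive multiple of $(1,\nabla c_1(\nu))$.
\end{lemma}

\begin{proof}
The matrix $L(x_0,N)=A(\nu)-cA_0$ is congruent to $\diag(c_j(\nu)-c)$, which gives its signature. If $A(\eta)w=0$ with $\eta\neq0$ and $w\ne0$, then \eqref{S} gives
\[
\ps{L(x_0,N)w}{w}=-c\ps{A_0w}{w}<0.
\]
So $(0,\eta)$ is not glancing, and $w\notin\ker L(x_0,N)$.

Suppose now that $N$ is fast and that $L(x_0,\xi)v=0$ with $\xi\notin\R N$. Then $\xi+c^{-1}\xi_tN=(0,\eta)$ with $\eta\neq0$ and $A(\eta)v=0$, which we have just excluded. Finally, first-order perturbation theory gives $\nabla c_1(\nu)\cdot\eta=\ps{A(\eta)v}{v}/\ps{A_0v}{v}$.
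\end{proof}

\subsection{Elasticity}
\begin{proof}[Proof of Theorem \ref{thm:elastic}]
We first add a null Lagrangian to the elastic energy. For a small constant $\gamma>0$, let
\[
\widetilde{\mathsf C}F=\mathsf CF+\gamma\bigl((\tr F)I-F^{T}\bigr).
\]
Then $\dv(\widetilde{\mathsf C}\nabla u)=\dv(\mathsf C\nabla u)$. If $F_s,F_a$ are the symmetric and antisymmetric parts of $F$, we have
\[
\ps{\widetilde{\mathsf C}F}{F}=\ps{\mathsf CF_s}{F_s}+\gamma\bigl(|\tr F_s|^2-|F_s|^2+|F_a|^2\bigr).
\]
So $\widetilde{\mathsf C}$ is symmetric and positive definite on all matrices near $x_0$. The $L^2$ function $U=(u,\dot u,F)=(u,\p_tu,\nabla u)$ satisfies
\[
\p_tu=\dot u,\qquad\p_t(\rho\dot u)-\dv(\widetilde{\mathsf C}F)=\mathscr Eu,\qquad\widetilde{\mathsf C}(\p_tF-\nabla\dot u)=0.
\]
This is a symmetric system with bounded zero-order coefficients, with $A_0=\diag(I,\rho I,\widetilde{\mathsf C})$ and
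\[
A(\eta)U=\bigl(0,\,-(\widetilde{\mathsf C}F)\eta,\,-\widetilde{\mathsf C}(\dot u\otimes\eta)\bigr).
\]
For $c\ne0$, the equation $A(\nu)U=cA_0U$ is equivalent to
\[
u=0,\qquad F=-c^{-1}\dot u\otimes\nu,\qquad\bigl(\mathsf C(\dot u\otimes\nu)\bigr)\nu=\rho c^2\dot u.
\]
The non-zero speeds are therefore $\pm c_1,\pm c_2,\pm c_3$, counted with multiplicity. If $A(\eta)U=0$ and $\eta\neq0$, then $\dot u=0$, and $\ps{A(\nu)U}{U}=-2\re\ps{(\widetilde{\mathsf C}F)\nu}{\dot u}=0$. Thus \eqref{S} holds.

The conclusions of Lemma \ref{lem:static} are unchanged when $N$ is multiplied by a non-zero real number. Part (i) now follows from Theorem \ref{thm:static}, whose condition \eqref{pc} is void. Part (ii) follows from Theorem \ref{thm:corner}.
\end{proof}

\subsection{Crystal optics}
Consider the Maxwell system
\[
\p_t(\varepsilon E)=\operatorname{curl}H,\qquad\p_t(\mu H)=-\operatorname{curl}E,
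\]
where $\varepsilon,\mu$ are arbitrary positive definite Lipschitz matrices. Here $A(\eta)(E,H)=(-\eta\times H,\eta\times E)$. In a static mode both fields are parallel to $\eta$, so that the flux $2\re\,\nu\cdot(E\times\bar H)$ vanishes. Hence \eqref{S} holds, and both parts of Theorem \ref{thm:elastic} are true for $L^2_{loc}$ electromagnetic fields, with $c_1\ge c_2$ the two speeds of light. The condition $c_1(\nu)>c_2(\nu)$ means that $\nu$ is not an optic axis.

\subsection{Magnetohydrodynamics}
Let $U,\widetilde U$ be Lipschitz solutions of a quasilinear symmetric system $\sum A_j(U)\p_jU=0$, with smooth $A_j$. Their difference satisfies \eqref{ineq} for the Lipschitz coefficients $A_j(U(x))$. Theorem \ref{thm:corner} is thus also a nonlinear uniqueness result. We check \eqref{R+} for ideal compressible magnetohydrodynamics in its usual symmetric form.

Let $\rho,a>0$ be the density and the sound speed at $x_0$, and let $U_0$ and $B$ be the velocity and the magnetic field. Write $w=(\pi,\mathbf u,\mathbf b,\varsigma)$ for the variations of pressure, velocity, magnetic field and entropy. With $\omega=-\xi_t-U_0\cdot\eta$ and $\Pi=\pi+B\cdot\mathbf b$, the equation $L(x_0,\xi)w=0$ reads
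\begin{equation}\label{mhd}
\begin{aligned}
\omega\pi&=\rho a^2\,\eta\cdot\mathbf u,&\qquad\omega\rho\mathbf u&=\Pi\eta-(B\cdot\eta)\mathbf b,\\
\omega\mathbf b&=(\eta\cdot\mathbf u)B-(B\cdot\eta)\mathbf u,&\omega\varsigma&=0.
\end{aligned}
\end{equation}
Assume that the fast magnetosonic speed $c_f$ in the direction $\nu$ is simple. It then exceeds the Alfv\'en speed $c_a=\rho^{-1/2}|B\cdot\nu|$. Let $N$ be the covector with $\eta=\nu$ and $\omega=c_f$, and let $w\neq0$ solve \eqref{mhd} for $N$. Clearly $\mathbf u\ne0$. If we had $\Pi=0$, the equations would give
\[
(c_f^2-c_a^2)\mathbf b=c_f(\nu\cdot\mathbf u)B,\qquad0=\Pi=(\nu\cdot\mathbf u)\Bigl(\frac{\rho a^2}{c_f}+\frac{c_f|B|^2}{c_f^2-c_a^2}\Bigr),
\]
and then $\nu\cdot\mathbf u=0$, $\mathbf b=0$, $\mathbf u=0$. Hence $\Pi\neq0$.

Suppose that $w$ also solved \eqref{mhd} for some $\xi\notin\R N$. Subtracting a multiple of $N$, we could assume $\omega=0$ and $\eta\neq0$. We would get successively $\eta\cdot\mathbf u=0$, $B\cdot\eta=0$ and $\Pi=0$, a contradiction. So \eqref{R+} holds, and Theorem \ref{thm:corner} applies at every simple fast magnetosonic front.

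\end{document}
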